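\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}\newcommand{\JJ}{\mathbb J}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\vp}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\pw}{\partial_\omega}\newcommand{\id}{\mathrm{id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\newtheorem{nota}[theo]{Notations}
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Invariant tori in ultradifferentiable classes:\\ the optimal arithmetic condition}}
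\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the persistence of an invariant torus with frequency $\omega\in\RR^d$ for Hamiltonians whose Fourier transforms decay like $e^{-s\vp(|\xi|)}$, where $\vp$ is a concave weight. We allow every non-quasianalytic weight, and also every quasianalytic weight that is smaller than $t$ by some iterated logarithm. We prove that Kolmogorov's theorem holds for all $s>0$ if and only if $\log(1/|\omega\cdot k|)\le o(\vp(|k|))$, which is the condition for solving the \emph{linear} cohomological equation. This determines the optimal condition for Gevrey Hamiltonians, left open by Bounemoura and F\'ejoz. It also proves, for Hamiltonians and for vector fields on tori, Bounemoura's conjecture that the linear and nonlinear conditions agree in non-quasianalytic classes. The proof counts the steps of a Newton iteration at which a large loss can occur, and bounds the nonlinear threshold for $s$ by a multiple of order $d$ of the linear one. Examples of \emph{multiple} amplification show that this order is correct.
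\end{abstract}

\tableofcontents

\section{Introduction}

We consider Hamiltonians on $\TT^d\times\RR^d$, where $\TT=\RR/2\pi\ZZ$ and $d\ge2$, of the form
\begin{equation}\label{ham}
H(x,I)=H_0(I)+f(x,I),\qquad \nabla H_0(0)=\omega,\qquad \det\nabla^2H_0(0)\ne0 .
\end{equation}
Here $f$ is small, and throughout the paper $\omega\cdot k\neq0$ for all $k\in\ZZ^d\setminus0$. Kolmogorov's problem is to find an embedding $K$ of $\TT^d$, close to $\iota(\theta)=(\theta,0)$, such that
\begin{equation}\label{inv}
X_H\circ K=\pw K,\qquad \pw:=\omega\cdot\partial_\theta ,
\end{equation}
where $X_H$ is the Hamiltonian vector field.

We measure regularity by a concave weight $\vp$, asking that Fourier transforms decay like $e^{-s\vp(|\xi|)}$ for some \emph{width} $s>0$. The weight $\vp(t)=t$ gives analytic functions, and $\vp(t)=t^{1/\alpha}$ with $\alpha>1$ gives the Gevrey classes. A weight is \emph{non-quasianalytic} if $\int_1^\infty\vp(t)t^{-2}dt<\infty$. We measure the small divisors by
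\begin{equation}\label{beta}
\beta=\beta_\vp(\omega):=\limsup_{|k|\to\infty}\frac{\log(1/|\omega\cdot k|)}{\vp(|k|)}\in[0,\infty].
\end{equation}
The linear equation $\pw u=g$ loses an amount $\beta$ of width. It is solvable for all widths exactly when $\beta=0$.

In the analytic class the linear condition does not govern nonlinear problems. With $\Psi(Q)=\max_{0<|k|\le Q}|\omega\cdot k|^{-1}$, the usual hypothesis there is the stronger condition $\int^\infty Q^{-2}\log\Psi(Q)\,dQ<\infty$ of Bruno and R\"ussmann \cite{Br,Ru}. Yoccoz proved it necessary for the local linearization of circle diffeomorphisms \cite{Y}.\footnote{See \cite{AC,C+} for recent work on this condition with several frequencies.}

For Gevrey Hamiltonians, Popov \cite{Po} solved \eqref{inv} when $\omega$ is Diophantine. Bounemoura and F\'ejoz \cite{BF1} did so when
\begin{equation}\label{BR}
\int^\infty Q^{-1-1/\alpha}\log\Psi(Q)\,dQ<\infty .
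\end{equation}
Following Bessi \cite{Be}, they also showed that the torus can be destroyed when $\beta>0$. These two conditions do not meet, and the optimal one was left open. Their memoir \cite{BF2} gives sufficient conditions of the same integral type for other ultradifferentiable classes. Later Bounemoura \cite{Bo} conjectured that in every reasonable non-quasianalytic class the condition for the linear problem is also optimal for nonlinear problems. He proved this for the linearization of vector fields on the torus in the Gevrey classes. To our knowledge that is the strongest earlier result on the conjecture.

In this paper we prove the conjecture, both for Kolmogorov's problem and for vector fields, for all concave non-quasianalytic weights (Corollary \ref{opt}). Non-quasianalyticity turns out to play no real role. The same result holds, for instance, when $\vp(t)\sim t/\log\log\log t$.

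\subsection{Iteration estimate}

We solve \eqref{inv} by Newton's method, in steps labelled by the \emph{levels} $t_j=(3/2)^j$. At level $t$ we divide only by those $\omega\cdot k$ whose modulus is at least $e^{-t}$. The other nonzero modes have length at least
\[
N(t):=\min\{|k|:\ k\in\ZZ^d\setminus0,\ |\omega\cdot k|<e^{-t}\},
\]
and we make them small by narrowing the complex strip on which we work. Proposition \ref{step} shows that the step at level $t_j$ narrows the strip by a constant times the \emph{loss}
\[
\ell_j:=t_j/N(t_j).
\]

Since $H$ is not analytic, we replace it at level $t_j$ by a truncation. Put $\rho(y)=y/\vp^{-1}(y)$. The truncation can be used on a strip whose width is comparable to $s\rho(32t_j/s)$. The iteration can therefore be completed if, for a small enough $c>0$ and all large $j$,
\begin{equation}\label{need}
\sum_{i\ge j}\ell_i\le c\,s\,\rho(32t_j/s).
\end{equation}

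\subsection{Counting the large losses}

If $\beta<b$, then $\ell_i\le b\rho(t_i/b)$ for each large $i$. For Gevrey weights these bounds decay geometrically, and \eqref{need} follows when $s/b$ is large. For $\vp(t)\sim t/\log^at$ their sum is too large by a factor $j$ when $a>1$, and is infinite when $a\le1$.

We take the way around this from Williams's work \cite{W} on weakly stable hyperbolic boundary problems. There an iteration estimate attaches an amplification factor to each step of a monotone chain of modes. Any one factor may be large, but a geometric argument shows that the number of large factors in a chain is bounded independently of its length. Here the chain is the sequence of levels, and the geometry is that of the subspaces spanned by nearly resonant lattice vectors. We show in Proposition \ref{count} that, apart from negligible ones, the levels between $T$ and $e^{T/8d}$ fall into at most $d$ groups. Each group costs no more than a constant times the bound for a single level. This gives \eqref{need} whenever $s>\EE\beta$, with an \emph{amplification exponent} $\EE$ of order $d$ that is the same for all non-quasianalytic weights.

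\subsection{Multiple amplification and optimality}

Theorem \ref{destroy} shows that for $s<2\beta$ a generic potential has no $C^2$ invariant torus with frequency $\omega$. Thus $\beta=0$ is necessary for persistence at all widths.

One may ask whether the groups in the count really contribute separately. Theorem \ref{multi} shows that they can. We arrange, as in the examples of \cite{W}, that a mode amplified by one small divisor is fed by a resonance into a second one, and so on. The cascade that carries the growth is one-sided, so its leading term can be computed. It follows that $\EE$ must grow linearly with $d$.

\subsection{Remarks on the proofs}

Several ingredients are classical. The frame used in Proposition \ref{step} is that of \cite{LGJV}, and solving only part of the cohomological equation goes back to R\"ussmann \cite{Ru}. Approximation by analytic Hamiltonians is Moser's method \cite{Mo}, used for Gevrey classes in \cite{Po,Bo}. For Gevrey weights alone the count is not needed, and our argument then amounts to carrying the method of \cite{Bo} over to Hamiltonians. When $d=2$ the count reflects the familiar growth of the denominators of a continued fraction. The reduction of vector fields to Hamiltonians uses a device of Ma\~n\'e \cite{Ma}. Variational proofs that tori are destroyed go back to Mather, Forni and Bessi; see \cite{Be}.

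\begin{nota}
1) $|\cdot|$ is the Euclidean norm, $\av g$ is the mean of $g$ over $\TT^d$, and $\log_n$ is the $n$-fold iterated logarithm.

2) $\JJ=\left(\begin{smallmatrix}0&\mathrm{Id}\\-\mathrm{Id}&0\end{smallmatrix}\right)$ and $X_H=\JJ\nabla H$. The transpose $A^T$ involves no complex conjugation.
\end{nota}

\section{Assumptions and main results}

\begin{defn}
A \emph{weight} is a continuous, strictly increasing, concave function $\vp$ on $[0,\infty)$ with $\vp(0)=0$ and $\log t=o(\vp(t))$ as $t\to\infty$. For $s>0$, $\cA_s$ is the space of real functions on $\TT^d\times\RR^d$ of the form
\[
f(z)=\int_{\ZZ^d\times\RR^d}e^{i\xi\cdot z}\,d\mu(\xi),\qquad \|f\|_s:=\int e^{s\vp(|\xi|)}\,d|\mu|(\xi)<\infty .
\]
The functions that depend only on $x$ form $\cA_s(\TT^d)$, where $\|f\|_s=\sum|\hat f(k)|e^{s\vp(|k|)}$. We use the same notation for vector-valued functions.
\end{defn}

For any weight, $\vp$ is subadditive and $\vp(t)/t$ is nonincreasing. Hence
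\begin{equation}\label{rho}
\rho(y)=y/\vp^{-1}(y)\ \text{ is nonincreasing,}\qquad \rho(y)\ge e^{-o(y)}\ \text{ as }y\to\infty .
\end{equation}

\begin{ass}\label{A}
There is an integer $n\ge1$ such that $\vp(t)=O(t/\log_nt)$ as $t\to\infty$.
\end{ass}

\begin{rem}
1) Every non-quasianalytic weight satisfies Assumption \ref{A} with $n=1$, since $\int_1^Q\vp(t)t^{-2}dt\ge(\vp(Q)/Q)\log Q$.

2) Non-quasianalytic classes contain cutoff functions \cite{BMT}. A function that belongs to such a class near $\TT^d\times\{0\}$ therefore agrees, near that torus, with an element of some $\cA_s$, and small functions give small elements. In particular, the next theorem covers the Gevrey Hamiltonians of \cite{BF1}.
\end{rem}

\begin{theo}[Persistence]\label{kam}
Let $\vp$ be a weight satisfying Assumption \ref{A}, and suppose that
\[
s>\EE\,\beta_\vp(\omega),\qquad \EE:=2^{12}(n+1)d .
\]
Let $H_0=h(I)+f_0(I)$ be as in \eqref{ham}, with $h$ real-analytic near $0$ and $f_0\in\cA_s$. For every $\eta>0$ there is $\eps>0$ such that, whenever $\|f\|_s\le\eps$, equation \eqref{inv} has a solution with $\|K-\iota\|_{s/64}\le\eta$.
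\end{theo}

\begin{cor}[Vector fields]\label{vf}
Let $\vp,\omega,s$ be as in Theorem \ref{kam}. For every $\eta>0$ there is $\eps>0$ with the following property. Let $X=\omega+P$ be a vector field on $\TT^d$ with $\|P\|_s\le\eps$, and suppose that $\int X\,d\mu=\omega$ for some $X$-invariant probability measure $\mu$. Then there is a diffeomorphism $U$ with $X\circ U=\pw U$ and $\|U-\id\|_{s/64}\le\eta$.
\end{cor}

\begin{theo}[Destruction]\label{destroy}
Let $\vp$ be any weight and let $0<s<2\beta_\vp(\omega)$. For all $V$ outside a meagre subset of $\cA_s(\TT^d)$, equation \eqref{inv} for $H=\frac12|I|^2+V(x)$ has no solution $K=(U,\pw U)$ in which $U$ is a $C^2$ diffeomorphism homotopic to the identity.
\end{theo}

\begin{cor}[The optimal condition]\label{opt}
Under Assumption \ref{A} the following are equivalent.

(a) $\beta_\vp(\omega)=0$.

(b) For each $g\in\bigcup_{s>0}\cA_s(\TT^d)$ with $\av g=0$, the equation $\pw u=g$ has a solution in $\bigcup_{s>0}\cA_s(\TT^d)$.

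(c) The conclusion of Theorem \ref{kam} holds for every $s>0$ and every $H_0$ as in that theorem.

(d) The conclusion of Corollary \ref{vf} holds for every $s>0$.
\end{cor}

For the Gevrey class of order $\alpha>1$, condition \eqref{BR} can thus be replaced by $\log\Psi(Q)=o(Q^{1/\alpha})$, and by nothing weaker.

Our last result applies to weights such as $\vp(t)\sim t/\log^at$.

\begin{theo}[Multiple amplification]\label{multi}
Suppose that $\vp$ satisfies Assumption \ref{A} and that $\vp(2t)/\vp(t)\to2$. Let $d\ge3$, $p=\lfloor(d-1)/2\rfloor$ and $0<s<p$. There is $\omega\in\RR^d$ with $\beta_\vp(\omega)=1$ and the following property. For all $s',\eps>0$ there is a trigonometric polynomial $P$ with $\|P\|_s\le\eps$ such that $X=\omega+P$ is analytically conjugate to $\omega$, but no solution of $X\circ U=\pw U$ satisfies $\|U-\id\|_{s'}\le1$.
\end{theo}

Corollary \ref{vf} is deduced from Theorem \ref{kam} with the same $s$. So for these weights neither result holds with an exponent $\EE<\lfloor(d-1)/2\rfloor$.

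\section{Iteration estimate}

\subsection{Tools for the iteration estimate}

Let $|g|_r$ be the supremum of a periodic holomorphic function on $\{|\mathrm{Im}\,\theta|<r\}$. Let $|g|_{r,2}$ be the sum of these norms over the derivatives of order at most two. Given a level $t$, write
\[
g=\av g+\Pi g+\Pi'g ,
\]
where $\Pi$ keeps the modes with $|\omega\cdot k|\ge e^{-t}$. Since $|\hat g(k)|\le|g|_re^{-r|k|}$, we have for $0<\sigma<r\le1$
\begin{equation}\label{tools}
\begin{gathered}
|\partial g|_{r-\sigma}\le C\sigma^{-1}|g|_r,\qquad
|\pw^{-1}\Pi g|_{r-\sigma}\le C\sigma^{-d}e^{t}|g|_r,\\
|\Pi'g|_{r-\sigma}\le C\sigma^{-d}e^{-\sigma N(t)/2}|g|_r .
\end{gathered}
\end{equation}

Fix an invertible symmetric matrix $T_0$ and numbers $\Gamma,\eta_0>0$. Set
\[
\cU_r=\{(x,I):|\mathrm{Im}(x,I)|\le2r,\ |\mathrm{Re}\,I|\le\eta_0\},\qquad E(H,K)=X_H\circ K-\pw K .
\]
If $K$ is real on $\TT^d$ and $|K-\iota|_{r,2}$ is small, then $K$ maps $\{|\mathrm{Im}\,\theta|<r\}$ into $\cU_r$, by the mean value theorem.

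\subsection{One Newton step}

\begin{prop}[Iteration estimate]\label{step}
There are $\eta_1,C>0$, depending only on $d,\omega,T_0,\Gamma,\eta_0$, with the following property. Let $42\,t/N(t)\le\sigma<r\le1$, and let $H$ and $K$ be real-analytic. Suppose that

(a) $H$ is holomorphic near $\cU_r$, its derivatives of orders $1,2,3$ are bounded by $\Gamma$ on $\cU_r$, and $|\nabla^2H(x,0)-\mathrm{diag}(0,T_0)|\le\eta_1$ for real $x$;

(b) $|K-\iota|_{r,2}\le\eta_1$ and $|E(H,K)|_r\le e^{-10t}$.

Then there is a real-analytic periodic map $\Delta$ with $|\Delta|_{r-\sigma,2}\le C\sigma^{-C}e^{-8t}$. If this bound is at most $\eta_1$, then
\[
|E(H,K+\Delta)|_{r-\sigma}\le C\sigma^{-C}e^{-16t}.
\]
\end{prop}

\begin{proof}
We write $\prec$ for an inequality up to a factor $C\sigma^{-C}$, and put $E=E(H,K)$ and $r_i=r-i\sigma/3$. Each use of \eqref{tools} narrows the strip by $\sigma/3$. In the estimate of $\Pi'$ this gains the factor $e^{-\sigma N(t)/6}\le e^{-7t}$.

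\textbf{1. The frame.} Set
\[
L=\partial_\theta K,\quad Y=-\JJ L(L^TL)^{-1},\quad \Omega=L^T\JJ L,\quad A=\JJ\nabla^2H\circ K,\quad \cL=A-\pw .
\]
Then $L^T\JJ Y=\mathrm{Id}$, $A^T\JJ+\JJ A=0$ and $\cL L=\partial E$. For small $\eta_1$ the square matrix $(L\ Y)$ is close to the identity. We may therefore define $T,B,e_1,e_2$ by
\[
\cL Y=LT+YB,\qquad E=Le_1+Ye_2 .
\]
We have $|T|_r\le C$ and $|e_1|_r+|e_2|_r\le Ce^{-10t}$. On the real torus $T$ is close to $T_0$, so $\av T$ has a bounded inverse.

\textbf{2. The defects.} Write $K=(U,v)$. Then $\Omega_{ab}=\partial_b(v\cdot\partial_aU)-\partial_a(v\cdot\partial_bU)$, so $\av\Omega=0$. From $\pw L=AL-\partial E$ we get
\begin{equation}\label{dom}
\pw\Omega=-(\partial E)^T\JJ L-L^T\JJ\,\partial E .
\end{equation}
Hence $|\Pi\Omega|_{r_2}\prec e^{-9t}$. Since $|\Omega|_r\le C$, we also have $|\Pi'\Omega|_{r_1}\prec e^{-7t}$. Thus $|\Omega|_{r_2}\prec e^{-7t}$.

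Next, $\pw(L^T\JJ Y)=0$ gives
\[
\Omega T+B=L^T\JJ\cL Y=-(\cL L)^T\JJ Y=-(\partial E)^T\JJ Y ,
\]
so $|B|_{r_2}\prec e^{-7t}$. Finally,
\[
\Omega e_1+e_2=L^T\JJ E=-\nabla_\theta(H\circ K)-\Omega\omega
\]
has mean zero. Therefore $|\av{e_2}|\prec e^{-17t}$.

\textbf{3. The correction.} Put $y=\pw^{-1}\Pi e_2+y_0$, where the constant $y_0$ is chosen so that $g:=Ty+e_1$ has mean zero. Put $w=\pw^{-1}\Pi g$ and $\Delta=Lw+Yy$. Then
\[
|y|_{r_1}+|g|_{r_1}\prec e^{-9t},\qquad |w|_{r_2}\prec e^{-8t},\qquad |\Delta|_{r_3,2}\prec e^{-8t}.
\]
Since $\cL\Delta=(\partial E)w-L\pw w+(LT+YB)y-Y\pw y$, we obtain
\[
E+\cL\Delta=L\,\Pi'g+Y\big(\av{e_2}+\Pi'e_2+By\big)+(\partial E)w .
\]
On the strip of width $r_2$ each term on the right is $\prec e^{-16t}$.

If $|\Delta|_{r_3,2}\le\eta_1$, the segment from $K$ to $K+\Delta$ stays in $\cU_r$. By Taylor's formula, $E(H,K+\Delta)$ then differs from $E+\cL\Delta$ by at most $C|\Delta|_{r_3}^2\prec e^{-16t}$.
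\end{proof}

\section{Cascade estimates}

\subsection{Counting the large losses}

\begin{prop}\label{count}
Let $\vp$ be a weight, let $b>\beta_\vp(\omega)$, and put $c=1/(8d)$.

(a) For all large $T$,
\[
\sum_{T\le t_j<e^{cT}}\ell_j\le 6d\,b\,\rho(T/2b)+3e^{-cT}.
\]

(b) Under Assumption \ref{A}, as $j\to\infty$,
\[
\sum_{i\ge j}\ell_i\le\big(6(n+1)d+o(1)\big)\,b\,\rho(t_j/2b).
\]
\end{prop}

\begin{proof}
\textbf{1. }Since $b>\beta$ and no divisor vanishes, for all large $t$ we have
\begin{equation}\label{lin}
0<|\omega\cdot k|<e^{-t}\quad\Longrightarrow\quad|k|>\vp^{-1}(t/b).
\end{equation}
We also use that the sum of any finite set of levels is at most three times the largest one.

Put $R=e^{2cT}$. The levels in $[T,e^{cT})$ with $N(t_j)>R$ contribute at most $3e^{cT}/R=3e^{-cT}$.

\textbf{2. The groups.} To each remaining level attach the subspace
\[
S_j=\mathrm{span}_\RR\{k\in\ZZ^d:\ |k|\le R,\ |\omega\cdot k|<e^{-t_j}\}.
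\]
These subspaces are nonzero and nonincreasing in $j$, so they take at most $d$ values. Group the levels according to that value.

Let $t_*$ be the largest level in one group, and let $S$ be the subspace of the group. Choose a basis $k_1,\dots,k_m$ of $S$ consisting of lattice vectors with $|k_i|\le R$ and $|\omega\cdot k_i|<e^{-t_*}$. Let $t_j$ be any level in the group, and let $k$ realize the minimum $N(t_j)$. Then $k\in S$, say $k=\sum c_ik_i$.

Some $m\times m$ minor of $(k_1\ \cdots\ k_m)$ is a nonzero integer. Cramer's rule and Hadamard's inequality therefore give $|c_i|\le R^d$. For large $T$ it follows that
\[
|\omega\cdot k|<dR^de^{-t_*}=de^{T/4}e^{-t_*}\le e^{-t_*/2}.
\]
By \eqref{lin}, $N(t_j)>\vp^{-1}(t_*/2b)$ for \emph{every} level of the group. The whole group thus contributes at most
\[
\frac{3t_*}{\vp^{-1}(t_*/2b)}=6b\rho(t_*/2b)\le6b\rho(T/2b).
\]
This proves (a).

\textbf{3. }Let $T_0=t_j$ be large and set $T_{m+1}=e^{cT_m}$. Apply (a) with each $T=T_m$. The terms $6db\rho(T_m/2b)$ with $0\le m\le n$ add up to at most $6(n+1)db\rho(t_j/2b)$.

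For large $y$ we have $\vp^{-1}(y)\ge y$, so Assumption \ref{A} gives $\rho(y)\le C/\log_ny$. Taking logarithms $n$ times, we find that $\log_n(T_m/2b)\ge\frac c2T_{m-n}$ for $m>n$. All the remaining terms therefore add up to at most
\[
C\sum_{m\ge1}T_m^{-1}\le C'e^{-ct_j}.
\]
By \eqref{rho} this is $o(\rho(t_j/2b))$.
\end{proof}

\subsection{Proof of Theorem \ref{kam}}

\begin{proof}
\textbf{1. The widths.} Put $b=s/\EE>\beta$, and define
\[
Q_j=\vp^{-1}(32t_j/s),\qquad w_j=\frac{t_j}{Q_j}=\frac s{32}\,\rho(32t_j/s).
\]
The sequence $w_j$ is nonincreasing, tends to $0$, and satisfies $1/w_j=e^{o(t_j)}$. Since $s\ge64b$, we have $\rho(t_j/2b)\le\rho(32t_j/s)$. For large $j$, Proposition \ref{count}(b) then gives
\[
42\sum_{i\ge j}\ell_i\le256(n+1)d\,b\,\rho(32t_j/s)=2w_j .
\]
Set
\[
\sigma_j=42\ell_j+2^{-j}w_j,\qquad r_j=w_j+\sum_{i\ge j}\sigma_i .
\]
For large $j$ we have
\begin{equation}\label{widths}
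w_j\le r_j\le4w_j,\qquad r_{j+1}\le r_j-\sigma_j,\qquad 1/\sigma_j=e^{o(t_j)} .
\end{equation}

\textbf{2. The truncations.} Assume $\eps\le1$. Let $F=f_0+f$, and let $F_j$ be obtained by restricting the measure that defines $F$ to $|\xi|\le Q_j$. Put $H_j=h+F_j$. Fix $\eta_0$ so that $h$ is holomorphic near $\cU_r$ for small $r$.

For $|\xi|\le Q_j$, concavity gives
\[
2r_j|\xi|\le\frac s4\,\vp(Q_j)\frac{|\xi|}{Q_j}\le\frac s4\,\vp(|\xi|).
\]
Also $(1+|\xi|)^3\le Ce^{s\vp(|\xi|)/4}$. It follows that the derivatives of $H_j$ of order at most three are bounded on $\cU_{r_j}$ by a constant $\Gamma$ independent of $j$ and $f$. Since $e^{-s\vp(Q_j)/2}=e^{-16t_j}$, it also follows that
\begin{equation}\label{incr}
\sup_{\cU_{r_{j+1}}}|\nabla(H_{j+1}-H_j)|\le Ce^{-16t_j}.
\end{equation}
On the real domain $H-H_j$ is $O(e^{-16t_j})$ in $C^2$. Hypothesis (a) of Proposition \ref{step} therefore holds for $H_j$, with $T_0=\nabla^2H_0(0)$, when $j$ is large and $\eps$ is small.

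\textbf{3. The iteration.} We start at a large index $j_0$ with $K_{j_0}=\iota$. The truncation of $f_0$ is independent of $x$, so
\[
|E(H_{j_0},\iota)|_{r_{j_0}}\le Ce^{-16t_{j_0}}+C\eps .
\]
We choose $j_0$ first and then $\eps$, so that this is at most $e^{-10t_{j_0}}$.

Suppose that $(H_j,K_j)$ satisfies the hypotheses of Proposition \ref{step} with $(t,r,\sigma)=(t_j,r_j,\sigma_j)$, and put $K_{j+1}=K_j+\Delta_j$. By \eqref{widths} and \eqref{incr}, if $j_0$ is large,
\[
|\Delta_j|_{r_{j+1},2}\le e^{-7t_j},\qquad |E(H_{j+1},K_{j+1})|_{r_{j+1}}\le e^{-15t_j}=e^{-10t_{j+1}}.
\]
We may also assume that $\sum_{j\ge j_0}e^{-7t_j}\le\eta_1$, so the induction continues. The maps $K_j$ converge in $C^2(\TT^d)$ to a solution $K$ of \eqref{inv}.

\textbf{4. Regularity.} By concavity and \eqref{widths},
\[
s\vp(|k|)\le s\vp(Q_{j+1})\big(1+|k|/Q_{j+1}\big)\le32\,(t_{j+1}+r_{j+1}|k|).
\]
Hence
\[
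|\widehat{\Delta_j}(k)|\le e^{-7t_j-r_{j+1}|k|}\le e^{-5t_j}e^{-s\vp(|k|)/32}.
\]
Summing over $j$ and $k$ gives $\|K-\iota\|_{s/64}\le Ce^{-5t_{j_0}}$. This is at most $\eta$ when $j_0$ is large.
\end{proof}

\subsection{Proof of Corollary \ref{vf}}

\begin{proof}
We may assume that $\eta$ is small. Apply Theorem \ref{kam} to
\[
H=\omega\cdot I+\tfrac12|I|^2+\sum_lP_l(x)\sin I_l .
\]
The last term has norm at most $C\|P\|_s$, because $\vp$ is subadditive. The resulting torus $K=(U,v)$ is a graph $I=q(x)$ with $q$ small.

By \eqref{dom} and $\av\Omega=0$ we have $\Omega=0$. So $q=c+\nabla S$ for a constant $c$ and a periodic function $S$. Moreover $H$ has a constant value $e$ on the graph, since the flow there is minimal. For small $P$ and $I$,
\[
H\ge X\cdot I,\qquad I\cdot\partial_IH-H\ge\tfrac14|I|^2 .
\]

Put $I=q(x)$ in the first inequality and integrate against $\mu$. As $\int X\cdot\nabla S\,d\mu=0$, we get $e\ge c\cdot\omega$. Now put $(x,I)=K(\theta)$ in the second inequality and take the mean. As $\av{q(U)\cdot\pw U}=c\cdot\omega$, we get $c\cdot\omega-e\ge\frac14\av{|q\circ U|^2}$. Hence $q=0$, and $\pw U=\partial_IH(U,0)=X\circ U$.
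\end{proof}

\section{Multiple amplification and optimality}

\subsection{Proof of Theorem \ref{destroy}}

\begin{proof}
\textbf{1. A comparison inequality.} For $C^1$ maps $W$ of $\TT^d$ homotopic to the identity, set
\[
\cS_V(W)=\av{\tfrac12|\pw W|^2-V\circ W}.
\]
Let $K=(U,\pw U)$ be a torus for $V$ as in the theorem. The pullback of the symplectic form by $K$ is continuous, has mean zero, and is invariant under a minimal translation flow. It therefore vanishes. Thus $q:=\pw U\circ U^{-1}$ has the form $c+\nabla S$, and $\frac12|q|^2+V$ is constant. Completing the square gives
\begin{equation}\label{weier}
\cS_V(W)-\cS_V(U)=\tfrac12\av{|\pw W-q\circ W|^2}\ge0 .
\end{equation}

Suppose that $U'$ is a torus for $V+g$. Then $\cS_{V+g}(U')\le\cS_{V+g}(W)$ and $\cS_V(U')\ge\cS_V(U)$. Taking $W=U\circ\Phi$ in \eqref{weier}, we obtain
\begin{equation}\label{comp}
\av{g\circ U\circ\Phi}-\av{g\circ U'}\le\tfrac12\sup|\partial U|^2\,\av{|\pw\Phi-\omega|^2}.
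\end{equation}

\textbf{2. The test functions.} Let $\cV_m$ be the set of $V$ that have a torus for which $\partial U$ and $\partial(U^{-1})$ have $C^1$ norm at most $m$. It suffices to show that $\cV_m$ is nowhere dense. Suppose instead that it is dense in an open ball, and fix $V\in\cV_m$ in that ball, with torus $U$. Write $U^{-1}(x)=x+\gamma(x)$ and $J=\det\partial(U^{-1})$. Then $J$ is bounded above and below by positive constants depending only on $m$ and $d$.

Choose $b,b'$ with $s<b'<2b<2\beta$. Let $k$ tend to infinity along a sequence with $|\omega\cdot k|\le e^{-b\vp(|k|)}$, and let $x_k$ be a maximum point of $k\cdot\gamma$. Let $F\ge0$ be the product of $d$ Fej\'er kernels of degree $\lfloor|k|^{2/3}\rfloor$, normalized by $\av F=1$. For $\vartheta\in[0,2\pi]$ put
\[
g_\vartheta(x)=aF(x-x_k)\cos\big(k\cdot x+k\cdot\gamma(x_k)+\vartheta\big),\qquad a=e^{-b'\vp(|k|)} .
\]
This function has $O(|k|^d)$ modes, each of length $(1+o(1))|k|$ and with coefficient at most $a$. Hence $\|g_\vartheta\|_s\to0$.

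Let $\Phi_\vartheta$ be the inverse of the map
\[
\theta\mapsto\theta+\frac{k}{2|k|^2}\sin(k\cdot\theta+\vartheta),
\]
whose Jacobian is $1+\frac12\cos(k\cdot\theta+\vartheta)$. Differentiating gives $|\pw\Phi_\vartheta-\omega|\le|\omega\cdot k|$.

\textbf{3. }By a change of variables,
\[
\av{g_\vartheta\circ U\circ\Phi_\vartheta}=\big\langle g_\vartheta J\big(1+\tfrac12\cos(k\cdot x+k\cdot\gamma(x)+\vartheta)\big)\big\rangle .
\]
The average of this over $\vartheta$ is
\[
\tfrac a4\big\langle F(x-x_k)J(x)\cos\big(k\cdot\gamma(x)-k\cdot\gamma(x_k)\big)\big\rangle .
\]
On the set $|x-x_k|\le|k|^{-3/5}$ the argument of the cosine is $O(|k|^{-1/5})$, since $x_k$ is a critical point. The mass of $F(\cdot-x_k)$ outside this set tends to $0$. So for some $\vartheta$ we have $\av{g_\vartheta\circ U\circ\Phi_\vartheta}\ge c_ma$, with $c_m>0$ independent of $k$.

For large $k$ the potential $V+g_\vartheta$ lies in the ball. We can therefore find $V+g\in\cV_m$, with torus $U'$, such that $\sup|g-g_\vartheta|\le a/|k|$. The Jacobian $J'$ of $(U')^{-1}$ has a Lipschitz norm bounded in terms of $m$. It is thus uniformly within $o(1)$ of a trigonometric polynomial whose modes are shorter than $|k|/2$. Since $g_\vartheta$ has no such modes and $\av{|g_\vartheta|}\le a$, we get
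\[
\av{g_\vartheta\circ U'}=\av{g_\vartheta J'}=o(a).
\]
Now \eqref{comp} gives $c_ma-o(a)\le C_me^{-2b\vp(|k|)}$. This contradicts $b'<2b$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{opt}}]
Division of Fourier coefficients shows that (a) implies (b). Theorem \ref{kam} and Corollary \ref{vf} show that (a) implies (c) and (d).

Suppose that $\beta>0$. Choose $b>0$ and vectors $k_i$ with strictly increasing lengths such that $|\omega\cdot k_i|\le e^{-b\vp(|k_i|)}$. For $g=\sum|\omega\cdot k_i|\cos(k_i\cdot\theta)\in\cA_{b/2}(\TT^d)$, the Fourier coefficients of a solution of $\pw u=g$ would not tend to zero. So (b) fails. Statement (c) fails for $H_0=\omega\cdot I+\frac12|I|^2$, by Theorem \ref{destroy} and a shift of $I$.

Finally, let $e\perp k_i$ be a unit vector, and let $P=|\omega\cdot k_i|^{1/2}\cos(k_i\cdot x)\,e$. Then $\|P\|_{b/4}\to0$. The field $\omega+P$ is conjugate to $\omega$ by a shear of amplitude $|\omega\cdot k_i|^{-1/2}$, and the conjugacy is unique up to a translation. So (d) fails.
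\end{proof}

\subsection{Construction of the frequency}\label{freq}

We turn to Theorem \ref{multi}. Since $\vp(t)/t$ is monotone, the hypothesis implies that $\vp(\lambda t)/\vp(t)\to\lambda$ for every $\lambda>0$.

Given orthonormal vectors $u_1,\dots,u_p$ and an integer $m\geq 2$, put
\[
v_0=0,\qquad v_1=u_1,\qquad v_i=mv_{i-1}+2|v_{i-1}|u_i\quad(2\le i\le p),\qquad m_i=m^{p-i}.
\]
As $m\to\infty$ we have $\sum m_i|v_i|\sim pm^{p-1}$ and $\sum m_i|v_i-mv_{i-1}|\sim m^{p-1}$. Fix $s_1\in(s,p)$, and then fix $m$ so that
\begin{equation}\label{gain}
\sum m_i|v_i|>s_1\sum m_i|v_i-mv_{i-1}| .
\end{equation}

\textbf{1. One family of resonances.} Let $\omega'\in\RR^{d-p}\times\RR^p$ be Diophantine, meaning that $\inf_{k\ne0}|k|^d|\omega'\cdot k|>0$. Since $d-p>p$, we can take the $u_i$ in $\RR^{d-p}$, orthogonal to the first component of $\omega'$. For large $Q$ put
\[
k_i=(q_i,\mathbf e_i),\qquad \delta_i=e^{-\vp(|k_i|)} .
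\]
Here $q_i\in\ZZ^{d-p}$ is a lattice point nearest to $Qv_i$, and $\mathbf e_i$ is the $i$th standard basis vector of $\ZZ^p$. Then $\omega'\cdot k_i=O(1)$, and $\delta_{i+1}/\delta_i\to0$ as $Q\to\infty$.

Let $S$ be the real span of the $k_i$. The last $p$ coordinates show that every $k\in S\cap\ZZ^d$ has the form $\sum c_ik_i$ with integers $c_i$. If $i$ is the smallest index with $c_i\ne0$, then
\begin{equation}\label{long}
|k|\ge|k_i| .
\end{equation}
This is clear when $k$ is a multiple of $k_i$. Otherwise let $l>i$ be the largest index with $c_l\ne0$. The distance from $k_l$ to the span of $k_1,\dots,k_{l-1}$ is $(2+o(1))|k_{l-1}|$, and \eqref{long} follows.

\textbf{2. The other divisors.} Choose $\omega=\omega'+w_1+w_2$ at random, as follows. The vector $w_1\in S$ is such that the numbers $\omega\cdot k_i$ are independent and uniform in $[\delta_i,2\delta_i]$. Thus $w_1=O(1/Q)$. Independently, $w_2$ is uniform in the ball of radius $Q^{-1/2}$ in $S^\perp$. We claim that, with probability tending to one as $Q\to\infty$,
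\begin{equation}\label{dio}
|\omega\cdot k|\ge\tfrac12e^{-\vp(|k|)}\quad\text{for all }k\in\ZZ^d\text{ with }|k|>Q^{1/4d}.
\end{equation}
There are three cases.

If $k\notin S$, the Gram determinant of $k_1,\dots,k_p,k$ is a positive integer, so $\mathrm{dist}(k,S)\ge cQ^{-p}$. The inequality for $k$ then fails with probability at most $CQ^{p+1}e^{-\vp(|k|)}$.

If $k\in S$ and $|k|>3|k_p|$, it fails with probability at most $e^{-\vp(|k|)}/\delta_p\le e^{-\vp(|k|)/2}$. In both of these cases the sum of the probabilities over $|k|>Q^{1/4d}$ tends to $0$.

If $k\in S$ and $|k|\le3|k_p|$, the $c_i$ are bounded. With $i$ as in \eqref{long}, we then have $|\omega\cdot k|\ge\delta_i/2\ge\frac12e^{-\vp(|k|)}$. This proves the claim.

For $0<|k|\le Q^{1/4d}$ we have $|(\omega-\omega')\cdot k|=o(|\omega'\cdot k|)$ uniformly, because $\omega'$ is Diophantine. Since almost every vector is Diophantine, we can choose a Diophantine $\omega$ that satisfies \eqref{dio}.

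\textbf{3. The limit.} Repeat this construction along a rapidly increasing sequence $Q_1,Q_2,\dots$. We arrange that stage $j$ changes the divisors with $|k|\le Q_j^{1/4d}$ by a relative amount at most $2^{-j-2}$, and that this range contains the vectors $k_i$ of all earlier stages. The frequencies converge to a nonresonant $\omega$ with
\begin{equation}\label{final}
|\omega\cdot k|\ge ce^{-\vp(|k|)}\quad(k\ne0),\qquad \delta_i/2\le\omega\cdot k_i\le4\delta_i\quad\text{at every stage}.
\end{equation}
In particular $\beta_\vp(\omega)=1$.

\subsection{Proof of Theorem \ref{multi}}

\begin{proof}
We work at one stage $Q=Q_j$ of Section \ref{freq}, with $j$ large, and put $\Lambda=\vp(Q)$. Constants are independent of $j$, and $|\cdot|_\infty$ is the supremum over real $\theta$.

\textbf{1. A triangular vector field.} Put $\nu_1=k_1$ and $\nu_i=k_i-mk_{i-1}$ for $2\le i\le p$. For $i<p$, let $g_i\in S$ satisfy $\nu_{i+1}\cdot g_i=1$ and $\nu_l\cdot g_i=0$ for $l\ne i+1$. Let $g_p$ be a unit vector orthogonal to $S$. The $g_i$ are bounded. Define
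\[
P_\lambda(x)=\lambda\sum_{i=1}^pa_i\cos(\nu_i\cdot x)\,g_i,\qquad a_i=e^{-s_1\vp(|\nu_i|)} .
\]
Since $s_1>s$, we have $\|P_\lambda\|_s\le\eps$ for $-1\le\lambda\le1$ when $j$ is large.

The map $U_\lambda=\id+\sum z_ig_i$ conjugates $\omega$ to $\omega+P_\lambda$ provided that
\begin{equation}\label{tri}
z_0=0,\qquad\pw z_i=\lambda a_i\cos(\nu_i\cdot\theta+z_{i-1})\quad(1\le i\le p).
\end{equation}
By induction, $z_{i-1}$ depends only on $\nu_1\cdot\theta,\dots,\nu_{i-1}\cdot\theta$, so the right side has mean zero. By \eqref{final} and $\vp(t)=o(t)$, the equations have entire solutions with mean zero. The triangular form shows that $U_\lambda$ is a diffeomorphism. Any other solution of the conjugacy equation that is homotopic to the identity is $U_\lambda$ composed with a translation.

Suppose that the theorem fails for some $s',\eps$. Then $\|U_\lambda-\id\|_{s'}\le1$ for all $\lambda\in[-1,1]$ and all large $j$. Hence $\|z_i\|_{s'}\le CQ$.

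\textbf{2. Passage to complex $\lambda$.} For a fixed $L\ge1$, let $\Pi_L$ keep the modes with $0<|k|\le LQ$. By \eqref{long}, all modes of $z_i$ have length at least $|k_1|$. Together with \eqref{final}, this gives for $\lambda\in[-1,1]$ and large $j$
\[
|z_i|_\infty\le e^{-s'\Lambda/2},\qquad|z_i-\Pi_Lz_i|_\infty\le e^{-s'L\Lambda/2},\qquad|\pw^{-1}\Pi_Lg|_\infty\le e^{2L\Lambda}|g|_\infty .
\]
Let $M=\sum m_i$. Fix $L_p\ge1$ with $L_pQ\ge M\max|\nu_i|$, and put $L_{i-1}=(2+8/s')L_i$. Define functions that are entire in $\lambda$ by
\[
y_0=0,\qquad y_i=\lambda a_i\,\pw^{-1}\Pi_{L_i}\cos(\nu_i\cdot\theta+y_{i-1}).
\]
For $\lambda\in[-1,1]$ we have
\[
|y_i-z_i|_\infty\le e^{2L_i\Lambda}|y_{i-1}-z_{i-1}|_\infty+e^{-s'L_i\Lambda/2}.
\]
By induction $|y_i-z_i|_\infty\le e^{-s'L_i\Lambda/4}$, and hence $|y_i|_\infty\le e^{-s'\Lambda/5}$.

We claim that there are radii $R_i\in(0,1]$, independent of $j$, such that $|y_i|_\infty\le1$ for complex $|\lambda|\le R_i$. Take $R_0=1$. If the claim holds for $i-1$, then $|y_i|_\infty\le e^{3L_i\Lambda}$ on the disc $|\lambda|\le R_{i-1}$, while $|y_i|_\infty\le e^{-s'\Lambda/5}$ on its real diameter. Apply the two-constants theorem in each half-disc. It gives the claim for $i$, with $R_i/R_{i-1}$ depending only on $L_i$ and $s'$.

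Let $\kappa$ be the coefficient of $\lambda^Me^{ik_p\cdot\theta}$ in $y_p$. By Cauchy's inequality,
\begin{equation}\label{cauchy}
|\kappa|\le R_p^{-M}.
\end{equation}

\textbf{3. The one-sided cascade.} By the choice of $L_p$, the projections do not affect the terms of order at most $M$ in $\lambda$. In the expansion of $y_p$, each factor $\lambda$ comes with a factor $a_le^{\pm i\nu_l\cdot\theta}$. Since $k_p=\sum m_l\nu_l$ and $M=\sum m_l$, the terms that contribute to $\kappa$ contain exactly $m_l$ factors with index $l$, all with the plus sign.

Thus $\kappa$ is a finite sum, indexed by a set of rooted trees that does not depend on $j$. Each tree has $m_l$ nodes of type $l$, and the children of a node of type $l$ have type $l-1$. A tree contributes a fixed nonzero constant times
\[
\prod_la_l^{m_l}\ \prod_{\text{nodes }x}\frac1{\omega\cdot k(x)} ,
\]
where $k(x)$ is the sum of the vectors $\nu$ over $x$ and its descendants.

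If $x$ has type $l$, then $k(x)=k_l+\sum_{i<l}c_ik_i$ with bounded integers $c_i$. By \eqref{final}, $|\omega\cdot k(x)|$ is comparable to $\delta_l$ if $k(x)=k_l$. Otherwise it is at least $\delta_{l-1}/4$, which is much larger. There is exactly one tree in which $k(x)=k_l$ for every $l$ and every node of type $l$. It is the tree in which each node of type at least $2$ has $m$ children. This tree dominates the sum, and so
\[
|\kappa|\ge c\prod_l\Big(\frac{a_l}{\delta_l}\Big)^{m_l}
=c\exp\Big(\Lambda\Big[\sum m_l|v_l|-s_1\sum m_l|v_l-mv_{l-1}|+o(1)\Big]\Big).
\]
By \eqref{gain} the right side tends to infinity with $j$. This contradicts \eqref{cauchy}.
\end{proof}

\section{Discussion}

The conjecture of \cite{Bo} is stated for nonlinear small divisor problems in general, and for ``reasonable'' classes. We have proved it for two problems, Kolmogorov's and the linearization of vector fields, and for the classes defined by concave weights. Proposition \ref{count} involves only $\omega$ and $\vp$. It can therefore be used for any other problem that has an iteration estimate with losses $\ell_j$, but we have not carried this out.

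The result of \cite{Y} suggests that Assumption \ref{A} cannot simply be dropped, and our proof shows where it enters. Each window $[T,e^{cT})$ contributes a bounded number of losses of size $\rho(T)$, so what matters is the sum of $\rho$ along a tower of exponentials. Under Assumption \ref{A} only $n+1$ terms of that sum count. For the analytic weight $\rho$ is constant, and the sum diverges. We do not treat the analytic class, or the weights that are closer to it than every $t/\log_nt$.

Finally, the best exponent that is valid for all non-quasianalytic weights lies between $\lfloor(d-1)/2\rfloor$ and $2^{13}d$. We have not determined it, and we do not know whether the dependence of $\EE$ on $n$ is necessary.

\end{document}
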